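\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\def\R{\mathbb{R}}
\def\a{\mathfrak{a}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\u{\mathfrak{u}}
\def\Aff{\mathsf{Aff}}
\def\GL{\mathsf{GL}}
\def\SO{\mathsf{SO}}
\def\Ad{\mathsf{Ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conv}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}
\title[Margulis invariants and compact affine quotients]{Margulis invariants of cocompact actions and fundamental groups of compact affine quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study affine groups with completely reducible linear part that act cocompactly, without assuming that they are discrete or act properly. We show that the Margulis invariants of such a group point in all directions, provided the group is Zariski dense in $L\ltimes V$ and $L$ has compact center. As a consequence, we obtain new cases of the Auslander conjecture, in arbitrary dimension and with a unipotent radical of arbitrary nilpotency class. Namely, the conjecture holds when the Weyl group of the Levi factor contains $-1$ and the representations used to construct Margulis spacetimes occur only in the completely reducible quotient of the linear part.
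\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article concerns the fundamental groups of compact quotients $\Gamma\backslash X$, where $X=G/H$ is a contractible homogeneous space with non-compact isotropy. The basic example is affine space. A subgroup $\Gamma\subset\Aff(\R^n)$ is called \emph{crystallographic} if it acts properly discontinuously and cocompactly, and the Auslander conjecture \cite{Aus} predicts that it is then virtually polycyclic. We first recall what is known and then state our results.

\begin{conv}
An algebraic group is the group of real points of a Zariski connected linear algebraic group over $\R$. For a reductive group $L$ we fix a Cartan decomposition $L=K\exp(\a^+)K$. We put $A=\exp\a$ and $M=Z_K(A)$, and we let $w_0\in K$ represent the longest element of the Weyl group. Weights are weights of $\a$. The Cartan and Jordan projections are denoted by $\mu$ and $\lambda$.
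\end{conv}

\subsection{Known cases}
The Euclidean case is Bieberbach's theorem. The Lorentzian case is due to Goldman and Kamishima \cite{GK}, and Hanounah, Kath, Mehidi and Zeghib \cite{HKMZ} proved its analogue for homogeneous plane waves. The conjecture holds in dimension three by Fried and Goldman \cite{FG}, and up to dimension six by Abels, Margulis and Soifer \cite{AMS6}; see also Tomanov \cite{Tom}. It also holds for groups preserving a form of signature $(n-2,2)$ \cite{AMS2}.

Margulis \cite{Mar} showed that cocompactness cannot be omitted. His construction and its successors use a vector of the following kind.

\begin{definition}
A vector $v$ of an $L$-module is \emph{odd} if it is fixed by $MA$ and $w_0v=-v$.
\end{definition}

Smilga \cite{Smi} proved that if $L$ is semisimple and $V$ is irreducible with a non-zero odd vector, then a free group with Zariski dense linear part acts properly on $V$. The standard module of $\SO(q+1,q)$, with $q$ odd, is an example \cite{AMS1}. Hence no argument based on properness alone can exclude these modules. The usual way of adding cocompactness is to compare $n$ with the dimension of the symmetric space of $L$. This already fails for $\SO(4,3)$.

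\subsection{Fundamental groups of compact quotients}
Our main result allows arbitrary modules in the completely reducible quotient of the linear part. It puts no condition on the way the composition factors are glued together.

\begin{theorem}\label{main}
Let $\Gamma\subset\Aff(\R^n)$ be crystallographic, and let $L$ be a Levi factor of the identity component $G$ of its Zariski closure. Let $W\subset\R^n$ be a subspace invariant under the linear part of $G$, such that $\R^n/W$ is completely reducible. Assume one of the following:
\begin{itemize}
\item[(a)] $w_0=-1$ on $\a$, and $W$ contains no non-zero odd vector;
\item[(b)] the center of $L$ is compact, and $W^{MA}=0$.
\end{itemize}
Then $L$ is compact and $\Gamma$ is virtually nilpotent.
\end{theorem}

We have $w_0=-1$, for instance, on products of symplectic groups, special unitary groups, groups $\SO(p,q)$ with $p\ne q$, and groups of type $G_2$ or $F_4$. The second condition in (a) is empty when $L$ acts trivially on $W$.

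\begin{cor}
Let $\Gamma$ be crystallographic, with $w_0=-1$. If its linear part is unipotent on an invariant subspace and completely reducible on the quotient, then $\Gamma$ is virtually nilpotent.
\end{cor}

For example, the subspace may be spanned by any number of parallel vector fields of $\Gamma\backslash\R^n$.

\begin{remark}
We do not prove the full Auslander conjecture. The method says nothing when $W$ contains an odd vector, and outside case (b) it needs $w_0=-1$.
\end{remark}

\subsection{Cocompact actions without properness}
The action of $\Gamma$ on $\R^n/W$ is cocompact, but it need not be proper. The core of the article is a theorem about such actions.

Let $V$ be an $L$-module and let $g\in L\ltimes V$ be loxodromic, that is, $\lambda(g)$ lies in the interior of $\a^+$. Conjugate $g$ so that its linear part lies in $M\exp\lambda(g)$. The \emph{Margulis invariant} $\alpha(g)$ is the component in $V^{MA}$ of its translation part.

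\begin{theorem}\label{signs}
Let $L$ be a non-compact reductive group with compact center, and let $\Gamma$ be a Zariski dense subgroup of $L\ltimes V$. Assume that $\Gamma B=V$ for some compact set $B$.
\begin{enumerate}
\item There are $\gamma_n\in\Gamma$ and a compact set $B'$ such that $\gamma_nB'\cap B'\ne\emptyset$ and $|\chi(\mu(\gamma_n))|\to\infty$ for every non-zero weight $\chi$ of $V$.
\item Remove finitely many linear hyperplanes from the interior of $\a^+$. Then there is a component $\sigma$ of what remains such that $\{\alpha(g) : g\in\Gamma,\ \lambda(g)\in\sigma\}$ is non-empty and generates $V^{MA}$ as a convex cone.
\end{enumerate}
\end{theorem}

The idea of the proof is as follows. The graphs of a sequence with $\gamma_nB'\cap B'\neq\emptyset$ accumulate on affine relations. We choose the most degenerate such relation and compose it with itself through elements of $\Gamma$. This gives a closed semigroup of affine maps of a smaller space. It acts properly because the relation cannot degenerate further, and cocompactness then turns it into a group. So the question is reduced to one about proper actions.

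\subsection{More general homogeneous structures}
Tomanov \cite{Tom} extended the conjecture to spaces $G/H$ where $H$ contains a Levi factor of $G$. We work in this setting.

\begin{theorem}\label{general}
Let $G=L\ltimes U$ be an algebraic group with unipotent radical $U$, and let $H=L\ltimes U_0$ be an algebraic subgroup. Assume that the $L$-module
\[W=([\u,\u]+\u_0)/\u_0\]
satisfies (a) or (b). If a Zariski dense subgroup $\Gamma\subset G$ acts properly discontinuously and cocompactly on $G/H$, then $L$ is compact and $\Gamma$ is virtually nilpotent.
\end{theorem}

Its deduction from Theorem \ref{signs} is a nilpotent version of Margulis' opposite sign lemma \cite{Mar}.

\subsection*{Organization of the article}
Section \ref{prelim} collects facts on products of contracting elements, in the spirit of \cite{AMS0,Ben,Smi}. Section \ref{proper} treats proper actions with completely reducible linear part, which we need as a lemma. Theorem \ref{signs} is proved in Section \ref{nonproper}. Theorems \ref{general} and \ref{main} are proved in Section \ref{homog}.

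\section{Preliminary facts}\label{prelim}

Let $G=L\ltimes U$ be an algebraic group with unipotent radical $U$, and let $\ell:G\to L$ be the projection. All modules carry $K$-invariant scalar products for which $\a$ acts symmetrically.

For $v\in\a^+$, let $G^0$ be the centralizer of $v$. Let $G^\pm=\exp\g^\pm$, where $\g^\pm$ is the sum of the weight spaces whose weight is positive, respectively negative, on $v$. The set $\Omega=G^-G^0G^+$ is Zariski open, and the decomposition $g=g^-g^0g^+$ is given by regular maps on $\Omega$. If $g,h\in\Omega$ and $g^+h^-=n\,j\,n'\in G^-G^0G^+$, then
\begin{equation}\label{prod}
gh=\big(g^-\,g^0n(g^0)^{-1}\big)\ \big(g^0jh^0\big)\ \big((h^0)^{-1}n'h^0\,h^+\big).
\end{equation}
For $z\in G^0$ put $c(z)=\max(\|\Ad_z|_{\g^-}\|,\|\Ad_z^{-1}|_{\g^+}\|)$.

\begin{lemma}\label{limits}
Let $z_n\in G^0$ with $c(z_n)\to0$, and let $f_n\to f$ and $f_n'\to f'$ in $\Omega$. For large $n$:
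\begin{enumerate}
\item $g_n=f_nz_nf_n'$ lies in $\Omega$. Moreover $g_n^-\to f^-$, $g_n^+\to f'^+$, and $g_n^0=j_nz_nj_n'$ with $j_n\to f^0$ and $j_n'\to f'^0$.
\item $z_nf_n$ is conjugate to an element $z_nj_n\in G^0$ with $j_n\to f^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), move $f_n^+$ to the right of $z_n$, where it tends to $1$. Decompose the resulting right factor, and move its $G^-$-part to the left of $z_n$, where it also tends to $1$.

For (2), the map $x\mapsto z_n(f_nx)^-z_n^{-1}$ is a contraction near $1\in G^-$, and its fixed point $x_n$ tends to $1$. Then $x_n^{-1}z_nf_nx_n=z_n(f_nx_n)^0(f_nx_n)^+$. This element is conjugate to its $G^0$-part, because the latter expands $\g^+$.
\end{proof}

\begin{lemma}\label{indep}
Assume that $L$ has compact center. Let $\Gamma\subset G$ be a Zariski dense subgroup containing a conjugate of some $z\in G^0$ with $c(z^n)\to0$. Let $F:G^0\to\R$ be a continuous homomorphism, extended to $\Omega$ by $F(g)=F(g^0)$. If $F$ vanishes on $h'\Gamma h\cap\Omega$ for some $h,h'\in G$, then $F=0$.
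\end{lemma}
\begin{proof}
Let $fzf^{-1}\in\Gamma$. For $p\in h'\Gamma f\cap\Omega$, $q\in f^{-1}\Gamma h\cap\Omega$ and large $n$,
\[0=F(pz^nq)=F(p\,z^nq^-z^{-n})+nF(z)+F(q).\]
Letting $n\to\infty$ gives $F(z)=0$ and $F(q)=-F(p)$. So the analytic germ $\phi(x)=F(px)-F(p)$ on $G^-\cong\g^-$ vanishes at $z^nq^-z^{-n}$ for large $n$.

We claim that $\phi=0$. Split its Taylor series into polynomials $\phi_s$, where $\phi_s$ lies in the sum of the generalized eigenspaces of $\Ad_z$ with eigenvalues of modulus $s$. If $\phi\neq0$, take the largest $s$ with $\phi_s\ne0$. The sequence $\phi_s(z^nq^-z^{-n})$ is $o(s^n)$, and it satisfies a linear recurrence whose roots all have modulus $s$. Hence it is zero. Thus $\phi_s$ vanishes on the Zariski dense set of all $q^-$, a contradiction.

Therefore the left invariant derivatives of $F$ at $p$ vanish in the directions of $\g^-$. In the directions of $\g^0+\g^+$ they do not depend on $p$. The form $dF$ is rational and the points $p$ are Zariski dense, so $dF$ is left invariant. Being closed, it vanishes on $[\g,\g]\supset\a$. Hence $F$ is trivial on $L\cap G^0$, and so it is a regular function. Since it vanishes on a Zariski dense set, it is zero.
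\end{proof}

A \emph{chamber} of $G$ is a component $\sigma$ of the set of vectors in $\a^+$ on which no non-zero weight of $\g$ vanishes. For $v\in\sigma$ we have $G^0=MA\ltimes U^0$, where $U^0$ is the centralizer of $A$ in $U$. We then write $a(g)\in\a$ for the logarithm of the $A$-part of $g^0$. By the Jordan decomposition, an element with $\lambda(g)\in\sigma$ is conjugate to some $z\in G^0$ with $c(z^n)\to0$.

\begin{fact}\label{AMS}
Let $L$ be reductive.
\begin{enumerate}
\item \cite{AMS0,Ben} A Zariski dense subsemigroup of $L$ has a finite subset $F$ such that $gF$ contains a loxodromic element for every $g\in L$.
\item A Zariski dense subgroup of $G$ contains an element whose Jordan projection lies in a chamber.
\end{enumerate}
\end{fact}

Item (2) follows from Benoist's theorem \cite{Ben} that the limit cone is convex, with non-empty interior in the semisimple case. Indeed, apply it to the commutator subgroup. A weight vanishing on the cone then comes from the modulus of a character of $L$, and it is zero by Zariski density.

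Fix a chamber, a small neighborhood $O$ of $1$, and then a small $\varepsilon_0>0$. We call $g\in\Omega$ \emph{basic} if $g^\pm\in O$ and $c(g^0)\le\varepsilon_0$. Induction with \eqref{prod} shows that a product $g$ of $k$ basic elements lies in $\Omega$, that $g^\pm$ is uniformly close to $1$, and that $c(g^0)\le(2\varepsilon_0)^k$. Hence \eqref{prod} applies to any two such products, with $n,j,n'$ close to $1$.

\begin{lemma}\label{realize}
Let $\Gamma$ be Zariski dense and contain some $\gamma_0\in G^0$ with $c(\gamma_0^n)\to0$. Let $\gamma_n=f_nz_nf_n'\in\Gamma$, where $f_n,f_n'$ converge in $G$, $z_n\in G^0$ and $c(z_n)\to0$. Then there are $b,b'\in\Gamma$ such that $b\gamma_nb'$ is basic for large $n$. Its $G^0$-part is $j_nz_nj_n'$, with $j_n,j_n'$ bounded.
\end{lemma}
\begin{proof}
Move the limits of $f_n$ and $f_n'$ into $\Omega$ by elements of $\Gamma$. Then multiply on both sides by a large fixed power of $\gamma_0$, and apply Lemma \ref{limits}.
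\end{proof}

\section{Proper actions}\label{proper}

\begin{proposition}\label{R}
Let $\Gamma$ be a closed subgroup of $\Aff(V)$ acting properly and cocompactly. Assume that its Zariski closure is $L\ltimes V$, with $L\subset\GL(V)$ reductive. Then $\Gamma$ is amenable. In particular, $L$ has no non-compact simple factor.
\end{proposition}

\begin{proof}
\textsc{Step 1: reduction.} We use induction on $\dim V>0$. Suppose that $\Gamma\cap V\ne0$. Its span $V_1$ is $L$-invariant, and $\Gamma\cap V$ is cocompact in it. So $\Gamma/(\Gamma\cap V)$ acts properly and cocompactly on $V/V_1$, and we conclude by induction.

Suppose now that $\Gamma\cap V=0$. We will reach a contradiction. The Lie algebra of $\Gamma$ is an ideal meeting $V$ trivially. It therefore centralizes $V$, and so it is zero. By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure of the image of $\Gamma$ in $L/Z(L)$ has a solvable identity component. That component is normal, so the image is discrete. The kernel of $\Gamma\to L/Z(L)$ is central in $\Gamma$, hence in $L\ltimes V$, so it consists of translations and is trivial. Thus $\ell$ embeds $\Gamma$ as a discrete subgroup of $L$, and $L$ has a non-compact simple factor.

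\medskip
\textsc{Step 2: good elements.} For a chamber $\sigma$ of $L\ltimes V$, write $V=V^-\oplus V^0\oplus V^+$ and $d=\dim V^0$. For $v\in\sigma$, let $\kappa(v)$ be the least value of $|\chi(v)|$ over the roots and the non-zero weights of $V$. This function is concave and homogeneous. We abbreviate $\kappa(g)=\kappa(a(g))$.

Fix a large $\kappa_0$. We call $g\in\Gamma$ \emph{$\sigma$-good} if it is a product of elements $g_i\in\Gamma$ such that $\ell(g_i)$ is basic in $L$, $a(g_i)\in\sigma$ and $\kappa(g_i)\ge\kappa_0$. For good $g,h$ we have $a(gh)=a(g)+a(h)+O(1)$.

By Fact \ref{AMS} we may assume that $\Gamma$ contains some $\gamma_0$ with $\ell(\gamma_0)\in MA$ and $a(\gamma_0)$ in a chamber. We claim that every $\gamma\in\Gamma$ becomes good for some chamber after multiplication on both sides by elements of a fixed finite set.

Write $\ell(\gamma)=ke^\mu k'$. By Zariski density and compactness, there is $b'$ in a fixed finite set with $k'\ell(b')$ in a fixed compact subset of $L^-MAL^+$. Then $\ell(\gamma b')=fe^\mu n$, with $f\in L$ and $n\in L^+$ bounded. Choose $b$ in the same way for $\ell(b)f$. Then $\ell(b\gamma b')^\pm$ is bounded and $a(b\gamma b')=\mu+O(1)$. Finally, multiply on both sides by $\gamma_0^j$. This shrinks the $L^\pm$-parts and adds $2j\,a(\gamma_0)$. Each non-zero weight has modulus less than $\kappa_0$ for only boundedly many $j$, so some $j$ in a fixed range works.

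Denote by $t^\pm(g)\in V^\pm$ and $t^0(g)\in V^0$ the translation parts of $g^\pm$ and $g^0$. For good $g,h$, formula \eqref{prod} gives
\begin{equation}\label{est}
\begin{aligned}
|t^-(gh)|&\le C|t^-(g)|+Ce^{-\kappa(g)}\big(|t^0(g)|+|t^+(g)|+|t^-(h)|\big),\\
|t^+(gh)|&\le C|t^+(h)|+Ce^{-\kappa(h)}\big(|t^0(h)|+|t^+(g)|+|t^-(h)|\big),\\
|t^0(gh)|&\le|t^0(g)|+|t^0(h)|+C\big(|t^+(g)|+|t^-(h)|\big).
\end{aligned}
\end{equation}
We may assume $Ce^{-\kappa_0}\le1/2$. We will use two properties of words in good letters.
\begin{itemize}
\item[(T)] If $|t^\pm|+e^{-\kappa}|t^0|\le b$ for all letters, then a word of length $k$ has $|t^\pm|\le Cb$ and $|t^0|\le\sum|t^0(\text{letters})|+Cbk$.
\item[(D)] Suppose that the value $g$ of a word is known, and that $a(g_1)$ is known to lie in a given unit cube, where $g_1$ is the first letter. Then there are at most $C_0$ possibilities for $g_1$. The same holds for the last letter.
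\end{itemize}
Property (T) follows from \eqref{est} by induction. For (D), formula \eqref{prod} shows that $\ell(g_1)$ equals $\ell(g)^-e^{a(g_1)}$ times a bounded element, and $\ell(\Gamma)$ is discrete. The constant $C_0$ does not depend on the letters.

\medskip
\textsc{Step 3: a critical exponent.} For $\theta\ge0$ and good $g$ put
\[w_\theta(g)=|\det(\ell(g)^0|_{V^-})|\;e^{\theta\kappa(g)}.\]
Then $w_\theta(gh)\ge C_\theta^{-1}w_\theta(g)w_\theta(h)$.

Let $B_R\subset V$ be the ball of radius $R$, and fix a ball $B$ with $\Gamma B=V$. Make good, as in Step 2, every $\gamma$ such that $\gamma B$ meets $B_R$. The resulting elements $h$ satisfy $hB'\cap B_{CR}\ne\emptyset$ for a fixed ball $B'$. Since $\ell(h)^\pm$ is bounded, this implies $|t^\pm(h)|,|t^0(h)|\le C'R$ and
\[\mathrm{vol}(hB'\cap B_{CR})\le C'w_0(h)R^{\dim V^+}.\]
The sets $\gamma B$ cover $B_R$. Hence there is a chamber $\sigma$, fixed from now on, and for arbitrarily large $R$ a finite set $H_R$ of $\sigma$-good elements, such that
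\begin{equation}\label{cover}
\sum_{h\in H_R}w_0(h)\ge cR^{d+\dim V^-},\qquad |t^\pm(h)|,|t^0(h)|\le CR .
\end{equation}

Call $\theta$ \emph{admissible} if $\sum_{g\in F^k}w_\theta(g)\le e^{o(k)}$ for every finite set $F$ of good elements. The sum runs over distinct elements of $\Gamma$.

The value $0$ is admissible. Indeed, by (T), for $g\in F^k$ the elements $g^\pm$ are bounded and $|t^0(g)|=O(k)$. Hence $\mathrm{vol}(gB_F\cap B_{C_Fk})\ge c\,w_0(g)$ for a ball $B_F$ depending only on $F$. By properness, the sets $gB_F$ have bounded overlap. So the sum is $O(k^{\dim V})$.

It follows that $V^-\ne0$, as we now check. Applying Lemma \ref{realize} in $L$ to the powers of a good element, with varying $b$, we get good elements with infinitely many attracting flags. So there are good $g,h$ such that $h$ commutes with no positive power of $g$. The set $F=\{g^ihg^{m-i}:0\le i\le m\}$ has $m+1$ elements, and the diameter of $a(F)$ is bounded independently of $m$. By (D), $\#F^k\ge(m/C)^k$. If $V^-=0$, then $w_0=1$, and for large $m$ this contradicts admissibility.

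Large values of $\theta$ are not admissible, as the powers of one element show. Let $\theta$ be the supremum of the admissible values. Since $\kappa=O(k)$ on $F^k$, it is admissible.

On the other hand, $\theta+1/8$ is not admissible, and $a(F^k)$ meets only polynomially many unit cubes. So for any $C_1$ there are a large $\kappa_1$ and a finite set $\mathcal B$ of good elements, with $a(\mathcal B)$ in a unit cube and $\kappa=\kappa_1+O(1)$ on $\mathcal B$, such that
\begin{equation}\label{buffer}
\sum_{\beta\in\mathcal B}w_\theta(\beta)\ge C_1e^{-\kappa_1/8}.
\end{equation}
We fix such a set for $C_1=C_0C_\theta$. Constants may now depend on $\mathcal B$, but not on $R$.

\medskip
\textsc{Step 4: contradiction.} Let $m$ be the least integer with $m\kappa_1\ge2\log R$, and put $F=\mathcal B^mH_R\mathcal B^m$. We have $\kappa\ge\log R$ on $\mathcal B^m$. So \eqref{est} gives
\[|t^\pm|+e^{-\kappa}|t^0|\le C\quad\text{and}\quad|t^0|\le CR\quad\text{on }F.\]
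By (T), $t^\pm$ is bounded on all words in $F$.

Let $g=g_1\cdots g_k$ be such a word. By \eqref{prod},
\[g_1^{-1}g^-=(g_1^+)^{-1}\,n\,(g_1^0)^{-1}\]
with $n$ bounded. Fix a lattice in $V^0$, and let $z$ be a lattice point nearest to $t^0(g_1)$. The formula shows that $g_1^{-1}$ sends the point $g^-z$ into a fixed ball. By properness, $g$ and $z$ determine $g_1$ up to boundedly many choices. There are $O(R^d)$ choices for $z$. By (D), $g_1$ has at most $C_0^{2m}$ expressions as a word in $\mathcal B^mH_R\mathcal B^m$. Repeating this for each letter, and using \eqref{cover} and \eqref{buffer}, we obtain
\[\sum_{g\in F^k}w_\theta(g)\ge\Big(cR^{-d}e^{-m\kappa_1/4}\sum_{h\in H_R}w_\theta(h)\Big)^k\ge\big(c'R^{\dim V^--1/2}\big)^k.\]
For large $R$ this grows exponentially. But $\theta$ is admissible, a contradiction.
\end{proof}

\section{Cocompact actions}\label{nonproper}

In this section we prove Theorem \ref{signs}. Put $G=L\ltimes V$ and $E=V^{MA}$.

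\subsection{Limit relations}
Call a sequence $\gamma_n\in\Gamma$ \emph{recurrent} if $\gamma_ny_n=x_n$ for bounded sequences $x_n,y_n$. Constant sequences are allowed. After extraction, each root and each weight of $V$ has a finite or infinite limit on $\mu(\gamma_n)$. The Cartan decomposition then gives
\[\gamma_n=h_na_nh_n',\qquad h_n\to h,\quad h_n'\to h',\quad a_n\in A,\]
where the roots and weights with finite limit vanish on $\log a_n$. Let $v=\log a_n$ for one large $n$. We use the notation of Section \ref{prelim} for this $v$. Thus $V=V^-\oplus V^v\oplus V^+$ with $V^v=\ker v$, and $G^0=Z\ltimes V^v$ with $Z=Z_L(v)$. The elements $a_n$ are central in $G^0$, and $c(a_n)\to0$.

For $s\in\Aff(V^v)$ define an affine subspace of $V\times V$ by
\[\rho_s=\big\{\big(h(sw+u^+),\ h'^{-1}(w+u^-)\big) : w\in V^v,\ u^\pm\in V^\pm\big\}.\]
The graphs $\{(\gamma_ny,y)\}$ converge to $\rho_{\rm id}$. Conversely, any affine subspace that is a limit of graphs of elements of $\Gamma$ arises from a recurrent sequence. We call it a \emph{limit relation}. Its \emph{rank} is $\dim V^v$, that is, the dimension of its domain minus that of its kernel.

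From now on we fix a recurrent sequence of \emph{minimal rank}. Put
\[\Phi=\{(h'bh)^0 : b\in\Gamma,\ h'bh\in\Omega\}\subset Z\ltimes V^v,\]
which is a Zariski dense subset. Let $S\subset\Aff(V^v)$ be the closed semigroup generated by the image of $\Phi$.

\begin{proposition}\label{group}
The semigroup $S$ is a group, and it acts properly and cocompactly on $V^v$.
\end{proposition}

\begin{proof}
\textsc{Step 1: properness.} If $g=h'bh\in\Omega$, then
\[\rho_s\circ b\circ\rho_{s'}=\rho_{sg^0s'}.\]
This composition is transverse, because $\ell(g)(V^v\oplus V^+)$ is complementary to $V^-$ and $\ell(g)V^+$ is complementary to $V^-\oplus V^v$. Composition of relations is continuous at a transverse pair. Hence $\rho_s$ is a limit relation for every $s\in S$.

Let $s_k\in S$ send a bounded sequence to a bounded sequence. If the linear parts of the $s_k$ left every compact subset of $\GL(V^v)$, a subsequence of $\rho_{s_k}$ would converge to a limit relation of smaller rank. So $\{s\in S : sC\cap C\ne\emptyset\}$ is compact for every compact set $C$.

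\medskip
\textsc{Step 2: cocompactness.} Let $w\in V^v$, and choose $b\in\Gamma$ with $b^{-1}h'^{-1}w\in B$. The flag variety $L^-Z\backslash L$ is compact and $\Gamma$ is Zariski dense. So there is $b'$ in a fixed finite subset of $\Gamma$ such that $g=h'bb'h$ lies in $\Omega$ and $\ell(g^+)$ lies in a fixed compact set. The point $y=g^{-1}w$ is bounded independently of $w$, and
\[g^+y=(g^0)^{-1}(g^-)^{-1}w\in(g^0)^{-1}w+V^-.\]
The translation part of $g^+$ lies in $V^+$. Hence $(g^0)^{-1}w$ is the $V^v$-component of $\ell(g^+)y$, and it is bounded. We have shown that
\begin{equation}\label{cocpt}
\Phi\cdot C=V^v\quad\text{for some compact set }C.
\end{equation}

\textsc{Step 3: inverses.} Let $s\in S$. By \eqref{cocpt} we can choose inductively $s_i\in S$ such that the products $p_k=ss_1\,ss_2\cdots ss_k$ satisfy $p_k^{-1}(0)\in C$. By Step 1, the $p_k$ lie in a compact set. So there are $i<j$ with $p_i^{-1}p_j$ arbitrarily close to the identity. This element belongs to $sS$, and $S$ is closed. Hence $s^{-1}\in S$.
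\end{proof}

\subsection{Regularity}
\begin{proof}[Proof of Theorem \ref{signs}(1)]
By Propositions \ref{group} and \ref{R}, the non-compact simple factors of $Z$ act trivially on $V^v$. So $Z$ acts on each irreducible summand by similarities. Let $\vartheta:G^0\to\R^k$ list the logarithms of their ratios. Write $V^v=V^Z\oplus V_1$ with $V_1$ invariant. Let $\tau:G^0\to V^Z$ be the homomorphism given by the translation along $V^Z$.

The commutator subgroup of $S$ acts by isometries, and both $\vartheta$ and $\tau$ vanish on it. Its Zariski closure contains the translations of $V_1$. A closed group of Euclidean isometries acts cocompactly on some invariant affine subspace; this is Bieberbach's theorem, in its form for closed subgroups. Hence the commutator subgroup acts cocompactly on $V_1$. So any $s\in S$ can be modified, without changing $\vartheta(s)$ or $\tau(s)$, so that $s(0)-\tau(s)$ is bounded.

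By properness, $\vartheta$ is therefore bounded on every subset of $S$ on which $\tau$ is bounded. The subgroup $(\vartheta,\tau)(S)$ is cocompact in its linear span. It follows that $\vartheta=T\circ\tau$ on $S$, for some linear map $T$.

Thus $\vartheta-T\circ\tau$ vanishes on $h'\Gamma h\cap\Omega$. Lemma \ref{indep} applies: by Lemma \ref{limits}(2), the element $\gamma_nb$ has the required form when $h'bh\in\Omega$ and $n$ is large. So $\vartheta=T\circ\tau$ on $G^0$. In particular $\vartheta$ vanishes on $A$. This means that $V^v$ is the zero weight space $V^0$, which is the assertion.
\end{proof}

Since $Z$ is generated by $MA$ and its non-compact simple factors, we also get $V^Z=E$.

\subsection{Signs}
\begin{proof}[Proof of Theorem \ref{signs}(2)]
No non-zero weight of $V$ vanishes on $v$. So there is a unique chamber $\sigma_0$ of $G$ whose closure contains $v$.

Let $\xi$ be a non-zero linear form on $E$. By \eqref{cocpt}, $\xi\circ\tau$ is unbounded above on $\Phi$. By Fact \ref{AMS}(1), there is a product $p=(h'b_1h)^0\cdots(h'b_kh)^0$ with $\xi(\tau(p))>0$ whose linear part is loxodromic in $Z$. By Lemma \ref{limits}, the element $\gamma_nb_1\cdots\gamma_nb_k$ is conjugate to $a_n^kp_n$, where $p_n\to p$ in $G^0$. For large $n$ its Jordan projection lies in $\sigma_0$, and its Margulis invariant is $\tau(p_n)$. So the invariants $\alpha(g)$ with $\lambda(g)\in\sigma_0$ lie in no closed half-space.

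Now use the decomposition associated with $\sigma_0$. Let $J\subset\a\times E$ be the closure of the union of the rays through $(\lambda(g),\alpha(g))$, for $g\in\Gamma$ with $\lambda(g)\in\sigma_0$.

The cone $J$ is convex. Indeed, for generic $b,b'\in\Gamma$, Lemma \ref{limits} gives
\[(\lambda,\alpha)(g^nb\,g'^mb')=n(\lambda,\alpha)(g)+m(\lambda,\alpha)(g')+O(1)\]
as $n,m\to\infty$. By the previous paragraph, $J$ projects onto $E$.

It also has non-empty interior. Suppose that a linear form $F$ vanishes on $J$, and regard it as a homomorphism on $MA\ltimes V^0$. Take $g=fzf^{-1}\in\Gamma$ with $z\in MA\ltimes V^0$ and $a(z)\in\sigma_0$. Applying Lemma \ref{limits}(2) to $g^nb$, we see that $F$ vanishes on $f^{-1}\Gamma f\cap\Omega$. So $F=0$ by Lemma \ref{indep}.

Consequently the interior of $J$ contains a point $(u,0)$. We can choose $u$ outside the given hyperplanes. The component $\sigma$ containing $u$ has the required property, since $(u,e)$ is interior to $J$ for all small $e\in E$.
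\end{proof}

\section{Compact quotients of more general homogeneous spaces}\label{homog}

We take the hypotheses of Theorem \ref{general} and suppose that $L$ is not compact. We will show that the action on $X=G/H=U/U_0$ is not proper.

\subsection{Directions of the neutral displacement}
The group $G$ acts on the vector space $Y=U/[U,U]U_0$ through $L\ltimes Y$. The action of $\Gamma$ on $Y$ is cocompact. By Theorem \ref{signs}, there is a chamber $\sigma$ of $G$ such that the Margulis invariants in $E=Y^{MA}$ of the elements with $\lambda\in\sigma$ generate $E$ as a convex cone. After conjugating $\Gamma$, we may assume that it contains some $\gamma_0\in G^0$ with $a(\gamma_0)\in\sigma$. Let $\Gamma_\sigma$ be the semigroup generated by the basic elements of $\Gamma$.

Put $N=U^0$ and $N_0=N\cap U_0$. The group $G^0$ preserves the orbit $X^0=N/N_0$ of the base point $o$, and $A$ fixes it pointwise. For $g\in\Omega$ write $g^0=u(g)m(g)e^{a(g)}$ with $u(g)\in N$ and $m(g)\in M$. Let $t(g)$ be the image of $u(g)$ in $N_{\rm ab}=N/[N,N]$.

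A \emph{direction} is a limit of unit vectors $t(g_n)/|t(g_n)|$, where $g_n\in\Gamma_\sigma$, $|t(g_n)|\to\infty$ and $c(g_n^0)\to0$. The directions form a closed set. Let $\mathcal C$ be the convex cone they generate.

\begin{lemma}\label{cone}
The set of directions is invariant under $M$, and in case (a) also under $-w_0$. The cone $\mathcal C$ spans $N_{\rm ab}$ and projects onto $E$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma\cap\Omega$ and large $j$, the element $f=\gamma_0^j\gamma\gamma_0^j$ is basic, and $f^\pm$ is as close to $1$ as we like. Choose $j$ with $m(\gamma_0)^j$ close to $1$. By \eqref{prod}, replacing $g_n$ by $fg_n$ rotates the direction by approximately $m(\gamma)$. By Zariski density, the $m(\gamma)$ generate a dense subsemigroup of the image of $M$ in $\GL(N_{\rm ab})$. This proves $M$-invariance. It also shows that the rotations $m(f)$, $f\in\Gamma_\sigma$, are dense in that image.

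In case (a), put $z_n=w_0^{-1}(g_n^0)^{-1}w_0$. Then $c(z_n)\to0$, and $g_n^{-1}$ is the product of $z_n$ with bounded elements on both sides. Lemma \ref{realize}, applied to a subsequence, and $M$-invariance give invariance under $-w_0$.

Let $g\in\Gamma$ with $\lambda(g)\in\sigma$ and $\alpha(g)\ne0$. Lemma \ref{realize}, applied to its powers, gives basic elements $g_n$ with $|t(g_n)|=O(n)$, whose projection to $E$ is $n\alpha(g)+O(1)$. So $\mathcal C$ projects onto $E$.

Finally, suppose that $\mathcal C$ has zero image in a non-zero irreducible quotient $Q$ of the $M$-module $N_{\rm ab}$. The group $G^0$ acts on $Q$ by isometries, including all translations. Let $\bar t$ be the projection of $t$ to $Q$.

If $\bar t$ were bounded on $\Gamma_\sigma$, then $\gamma_0^j$ would tend to the identity of $Q$ along a subsequence. Let $j\to\infty$ along it in products of elements $\gamma_0^j\gamma\gamma_0^j$. We find that the semigroup generated by the $\gamma^0$, $\gamma\in\Gamma\cap\Omega$, has a bounded orbit in $Q$. It then has a fixed point, contrary to Zariski density.

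So there is $g\in\Gamma_\sigma$ with $|\bar t(g)|$ as large as we like. Fix a finite subset of $\Gamma_\sigma$ whose rotations are nearly dense, and then such a $g$. Define $g_{k+1}=g_kf_kg$, choosing $f_k$ in the finite set so as to nearly cancel the current rotation. Then $\langle\bar t(g_k),\bar t(g)\rangle$ grows linearly, while $|t(g_k)|=O(k)$. This yields a direction with non-zero image in $Q$, a contradiction.
\end{proof}

\subsection{Controllability at infinity}
Choose a decomposition $\n=\bigoplus_j\n_j$ adapted to the lower central series, and splittings $\n_j=\p_j\oplus(\n_j\cap\n_0)$, such that $\n_0=\bigoplus_j(\n_j\cap\n_0)$. We take all summands invariant under $M$ and $w_0$. The exponential map identifies $X^0$ with $\p=\bigoplus_j\p_j$, and we identify $N_{\rm ab}$ with $\n_1$.

Let $\delta_r$ be multiplication by $r^j$ on $\n_j$. As $r\to\infty$, the bracket conjugated by $\delta_r$ converges to the associated graded bracket; compare \cite{Pan}. The subspace $\n_0$ is a subalgebra for all these brackets. So the rescaled actions on $\p$ converge to a transitive action of the graded group $\hat N$.

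Let $\mathcal D$ be the interior of $-\mathcal C$. For $x,x'\in\p$ write $x\to x'$ if $x'=\exp(e_k)\cdots\exp(e_1)\,x$ in the limit action, for some $e_i\in\mathcal D$. We call such a product a \emph{control}.

\begin{lemma}\label{control}
We have $x\to x'$ for all $x,x'\in\p$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the compact linear group generated by $M$ and $-w_0$ in case (a), and by $M$ in case (b). By hypothesis, $\mathcal K$ has no non-zero fixed vector in the zero weight space of $W$. That space is the kernel of $\p\to Y^0$. Hence $\mathcal K$ has no non-zero invariant linear form on $\p_j$ for $j\ge2$, and its invariant forms on $\p_1$ factor through $E$.

We prove the statement for the quotients $X_j=\p_1\oplus\dots\oplus\p_j$, by induction on $j$. The fibers of $X_j\to X_{j-1}$ are the orbits of the translations by $\p_j$, and these translations commute with all controls. So
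\[\Sigma=\{p\in\p_j : o\to p\text{ in }X_j\}\]
is a semigroup. It is invariant under dilations, so it is a convex cone.

Since $\mathcal D$ generates the graded Lie algebra, the set of points reachable from $o$ has non-empty interior \cite{Kre}. By induction, some control sends an interior point into the fiber of $o$. Controls are diffeomorphisms, so $\Sigma$ has non-empty interior.

The cone $\Sigma$ is $M$-invariant. In case (a), we have $-w_0\mathcal D=\mathcal D$, so $x\to x'$ implies $w_0x'\to w_0x$. Thus $o\to p$ implies $w_0p\to o$, and therefore $o\to-w_0p$. So $\Sigma$ is $\mathcal K$-invariant in both cases.

If $\Sigma\ne\p_j$, some linear form is positive on its interior. Averaging over $\mathcal K$ gives an invariant one. For $j\ge2$ there is none. For $j=1$ it would factor through $E$, contradicting Lemma \ref{cone}. Hence $\Sigma=\p_j$, and with the induction hypothesis this proves the statement for $X_j$.
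\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{general}]
Put $|x|=\max_j|x_j|^{1/j}$ on $\p$, and $y(g)=u(g)^{-1}o$ for $g\in\Gamma_\sigma$. We claim that there is $r_0$ with the following property:
\[\text{if }|y(g)|\ge r_0,\text{ then }|y(gf)|\le\tfrac34|y(g)|\text{ for some }f\in\Gamma_\sigma.\]

By Lemma \ref{control} and compactness, finitely many controls suffice to bring every point of the unit sphere into the ball of radius $1/2$. The finitely many vectors of $\mathcal D$ that they use lie in the interior of the cone generated by $-e_1,\dots,-e_l$, for some directions $e_i$.

By \eqref{prod}, appending a letter $f$ to $g$ multiplies $y(g)$ on the left by an element of $N$. This element is bounded in terms of $f$, and its image in $N_{\rm ab}$ is
\[-m(g)\big(t(j)+m(j)t(f)\big),\qquad j=(g^+f^-)^0 .\]
Every direction is approximated by elements $f$ with $f^-$, and hence $j$, arbitrarily close to $1$: it suffices to prefix a large power of $\gamma_0$ whose rotation is close to $1$. The set of directions is $M$-invariant. So there is a finite set of letters such that, whatever $g$ and $i$ are, one of them produces a non-zero increment making an angle with $-e_i$ smaller than any prescribed bound.

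Let $r=|y(g)|$, and take the control assigned to $\delta_r^{-1}y(g)$. It defines a polygonal path in $N_{\rm ab}$. Appending $O(r)$ letters from our finite set, we can follow this path, dilated by $r$, with an error $o(r)$. After rescaling by $\delta_r^{-1}$, the steps have size $O(1/r)$ in $\n_1$ and $O(1/r^2)$ in the other layers. The projected paths have bounded length and converge uniformly as $r\to\infty$. So the rescaled products converge to the control, uniformly in $g$. This proves the claim.

Applying the claim repeatedly, we obtain arbitrarily long products $g$ of basic elements with $|y(g)|\le r_0$. They form an infinite set, since $c(g^0)\to0$. For each of them, the point $x=(g^+)^{-1}(g^0)^{-1}o$ and its image $gx=g^-o$ lie in a fixed compact subset of $X$. This contradicts properness.

Hence $L$ is compact, and $G$ has polynomial growth. The group $\Gamma$ is discrete and finitely generated, so it has polynomial growth too. By Gromov's theorem it is virtually nilpotent.
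\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Passing to a finite index subgroup, we may assume $\Gamma\subset G$. By Goldman and Hirsch \cite{GH}, the Zariski closure of a crystallographic group acts transitively on $\R^n$. The reductive group $L$ fixes a point, so $\R^n=G/H$ with $H=L\ltimes U_0$, and $\u/\u_0\cong\R^n$ as $L$-modules.

Since $\R^n/W$ is completely reducible, $U$ acts on it by translations, and $[U,U]$ acts on it trivially. Hence $([\u,\u]+\u_0)/\u_0$ is a submodule of $W$. It inherits hypothesis (a) or (b), and Theorem \ref{general} applies.
\end{proof}

\end{document}
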